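# Stratified cohomology and the four-step solvable fundamental group of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective curve of genus at least two over $\overline{\mathbb F}_p$. We prove that $X$ is determined as a scheme by the maximal four-step solvable quotient of its étale fundamental group, and hence by the corresponding quotient of its stratified fundamental group. No Galois action is given: we recover the Frobenius from the first stratified cohomology of finite stratified bundles. It follows that every isomorphism between prosolvable fundamental groups of such curves is geometric, and that the solvable form of Tamagawa's conjecture holds at the closed points of $M_g$.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. By a *curve* we mean a smooth connected projective curve over $k$ of genus $g\geq2$. Let $\pi(X)$ be the stratified fundamental group of a curve $X$, and let $\Pi=\pi^{\text{ét}}(X)$ be its profinite quotient [dS07]. We write $\Pi^{(m)}$ for the closed derived series and put
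$$\Delta_m(X)=\Pi/\Pi^{(m)}.$$

Bao, Hai and Thinh [BHT25] show that the cohomology of $\pi(X)$ is the stratified cohomology of $X$, and that it agrees with the cohomology of $\Pi$ for finite stratified bundles. They observe that the first cohomology group depends on the curve and not only on its genus. This leads one to ask how much of $X$ these groups remember.

Tamagawa conjectured that the fundamental group remembers the scheme $X$; see [Yan20] for the precise conjecture and its solvable form. He proved the analogue for punctured projective lines over $k$ [Tam03]. For projective curves, he showed that only finitely many curves over $k$ share a given fundamental group [Tam04], extending results of Pop–Saïdi [PS03] and Raynaud [Ray02]. If the Frobenius action is added to the data, the curve can be reconstructed by Mochizuki [Moc07], even from a metabelian quotient [BV20, Yam26].

Our main result needs no Frobenius action and uses only four steps of the derived series. Isomorphisms of schemes are not required to be $k$-linear.

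**Theorem 1** (Theorem 5.3.1). *Let $X_1,X_2$ be curves, and let $\alpha:\Delta_4(X_1)\to\Delta_4(X_2)$ be an isomorphism of profinite groups. There is a unique isomorphism of schemes $X_1\to X_2$ which induces the same map as $\alpha$ on the abelianizations. In particular, $X_2$ is a Frobenius twist of $X_1$.*

The maximal four-step solvable quotient of $\pi(X)$ has profinite quotient $\Delta_4(X)$, so it determines $X$ as well. We also obtain the following.

**Theorem 2** (Corollaries 5.4.1 and 5.4.2).

1. *For $m\geq1$, an isomorphism $\Delta_{m+4}(X_1)\to\Delta_{m+4}(X_2)$ induces on $\Delta_m$ a map which, up to conjugation, comes from a unique isomorphism of schemes. Likewise, outer isomorphisms of the prosolvable, or of the full, fundamental groups correspond bijectively to isomorphisms of schemes.*
2. *Let $X'$ be a smooth connected projective curve over an algebraically closed extension of $k$. If its prosolvable fundamental group is isomorphic to that of $X$, then $X'$ is the base change of a Frobenius twist of $X$.*

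We do not know whether four steps can be lowered to three. We make no claim about two curves neither of which is defined over $k$.

As in [PS03, Ray02, Tam04], the link between groups and geometry is Raynaud's theta divisor. The difficulty is that group cohomology only tells whether *some* multiple $p^ix$ of a point $x$ lies on this divisor, and over $k$ these multiples are very numerous. We overcome this by constructing points on a divisor all of whose $p$-power multiples avoid a given subset of codimension two. We combine this with a separation theorem for theta divisors in cyclic towers. The outcome is that an isomorphism which respects Frobenius on almost all Tate modules is geometric. Jordan's theorem, used as in Serre's independence criterion [Ser13], then shows that every isomorphism has this property.

Section 2 expresses stratified cohomology through theta divisors. Section 3 constructs the points just mentioned, and Section 4 proves the separation theorem. Section 5 recovers the Frobenius and then the curve. A linear independence statement is proved in the Appendix.

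## 2. Stratified cohomology and theta divisors

### 2.1. Notation

Let $J$ be the Jacobian of $X$, with principal polarization $\theta$. Put $H=\Delta_1(X)=\prod_\ell H_\ell$. Then $H=\varprojlim J[n](k)$ and $J(k)=H\otimes\mathbb Q/\mathbb Z$.

Choose a model of $X$ over $\mathbb F_q$ with a rational point. Write $\mathfrak G=\operatorname{Gal}(k/\mathbb F_q)=\prod_r\mathfrak G_r$, with $\mathfrak G_r\cong\mathbb Z_r$. Let $\varphi=(\varphi_r)$ be the Frobenius, and let $\Pi\rtimes\mathfrak G$ be the arithmetic fundamental group. The group $\mathfrak G$ has finite index in the group $\operatorname{Aut}(X)$ of scheme automorphisms.

**Lemma 2.1.1.**

1. *If $Y\to X$ is an étale Galois cover with group $G$ and $\ell\neq p$, then $\mathbb Z[G]$ acts faithfully on $H_1(Y,\mathbb Z_\ell)$, hence on the Jacobian of $Y$.*
2. *An element of $\operatorname{Aut}(X)$ acting trivially on $\det H_\ell$ for almost all $\ell$ is $k$-linear. If it acts trivially on $H_\ell$ for almost all $\ell$, it is the identity.*

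*Proof.* (1) By the Lefschetz formula, $H_1(Y,\mathbb Q_\ell)$ contains the regular representation.

(2) The action on $\det H_\ell$ is the $g$-th power of the cyclotomic character. By Zsigmondy's theorem, $k$ is generated by the roots of unity of prime order outside any given finite set. Since $\operatorname{Aut}(k)$ is torsion-free, the first claim follows. The second follows because $\operatorname{Aut}_k(X)$ acts faithfully on $H_\ell$. ∎

### 2.2. Ordinary representations

Representations are continuous and finite-dimensional over $k$. A representation $\rho$ of $\Pi$ gives a finite stratified bundle $E_\rho$. Let $\rho^{[i]}$ be the twist of $\rho$ by the $p^i$-th power map of $k$, so that $F^*E_\rho=E_{\rho^{[1]}}$ for the absolute Frobenius $F$.

We identify characters with the points of $J$ of order prime to $p$; thus $x^{[i]}=p^ix$. If $y$ is a character of a cover $f:Y\to X$, then $E_{\operatorname{Ind}y}=f_*y$.

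The group $\mathfrak G$ acts on isomorphism classes of representations, through its actions on $\Pi$ and on the coefficients. The bundle $E_{\sigma\rho}$ is the Galois conjugate of $E_\rho$. For an isomorphism of groups $\alpha$ we put $\alpha\rho=\rho\circ\alpha^{-1}$.

For a bundle $W$ with $\chi(W)=0$, put
$$\Theta(W)=\{L\in J:\ H^0(X,W\otimes L)\neq0\}.$$
This is either $J$ or a determinantal divisor of class $\operatorname{rk}(W)\theta$. Let $B=F_*\mathcal O_X/\mathcal O_X$. This bundle has rank $p-1$ and $\chi(B)=0$, and its formation commutes with étale pull-back. Raynaud proved that $\Theta(B)\neq J$ [Ray82], and Joshi that $B$ is stable [Jos04]. We write $\Theta(\rho)=\Theta(B\otimes E_\rho)$.

Call $\rho$ *ordinary* if
$$\dim H^1(\Pi,\rho)-\dim H^0(\Pi,\rho)=(g-1)\dim\rho.$$

**Lemma 2.2.1.** *A representation $\rho$ is ordinary if and only if $0\notin\Theta(\rho^{[i]})$ for all $i\geq0$. An isomorphism $\Delta_4(X_1)\to\Delta_4(X_2)$ preserves ordinarity of representations of $\Delta_3$.*

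*Proof.* By [BHT25, §§2.2, 3.1, 3.2],
$$H^1(\Pi,\rho)=H^1_{\rm str}(X,E_\rho)=\varprojlim_i H^1(X,E_{\rho^{[-i]}}).$$
This system is periodic. By Riemann–Roch, its terms have dimension $(g-1)\dim\rho+\dim H^0(\Pi,\rho)$. The kernels of its transition maps are the groups $H^0(X,B\otimes E_{\rho^{[i]}})$. This gives the first claim.

If $\rho$ factors through $\Delta_3$, every $1$-cocycle factors through $\Delta_4$. Since $H$ determines $g$, the second claim follows. ∎

**Lemma 2.2.2.** *If $\rho$ is irreducible, then $B\otimes E_\rho$ is stable and determines $\rho$.*

*Proof.* On a Galois cover $Y$ trivializing $\rho$, the bundle becomes $B_Y\otimes_k\rho$, with $B_Y$ stable. Its equivariant subbundles of the same slope correspond to subrepresentations. Homomorphisms are computed in the same way. ∎

## 3. Torsion points on abelian varieties

### 3.1. Two density lemmas

Let $A$ be an abelian variety over a finite field $\mathbb F_Q$. For a finite set $\Sigma$ of primes, $A[\Sigma^\infty]$ denotes the group of $k$-points whose order involves only primes in $\Sigma$. The following lemma is due to Boxall [Box95].

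**Lemma 3.1.1.** *If $p\notin\Sigma$ and $Z\subsetneq A_k$ is closed, then $Z\cap A[\Sigma^\infty]$ lies in finitely many proper algebraic subgroups.*

*Proof.* We may assume that $Z$ is irreducible and that $Z\cap A[\Sigma^\infty]$ is dense in $Z$. After dividing by the reduced stabilizer of $Z$, we must show that $Z$ is a point. Put $\nu=\prod_{\ell\in\Sigma}\ell$, and enlarge $\mathbb F_Q$ so that $Z$ and the points of $A[\nu^2]$ are rational.

Let $t\in Z\cap A[\Sigma^\infty]$ be non-rational. Let $e$ be the order of $(\varphi-1)t$, and let $\ell$ be a prime factor of $e$. Then $w=(\varphi^{e/\ell}-1)t$ has order $\ell$, and $t\in Z\cap(Z-w)$. There are finitely many such $w$, and these intersections are proper in $Z$. Hence $Z$ is a point. ∎

We shall use this as follows. Let $\mathcal G\subset A[\Sigma^\infty]$ be divisible and Zariski dense. The points $t\in\mathcal G$ with $p^it\in Z$ for some $i$ lie in finitely many proper subgroups of $\mathcal G$. A divisible group is never a finite union of proper subgroups, since by Neumann's lemma one of them would have finite index.

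**Lemma 3.1.2.** *Let $M\subset M'$ be finite sets of primes with $p\in M'$. Let $K$ be the union of the fields $\mathbb F_{Q^m}$ with $m$ prime to $M$. For $\ell\notin M'$, the group $A(K)[\ell^\infty]$ is divisible. There is a finite set $\Sigma$, disjoint from $M'$, such that $A(K)[\Sigma^\infty]$ is Zariski dense.*

*Proof.* The order of $\operatorname{Gal}(k/K)$ is prime to $\ell$, so taking invariants is exact on $\ell$-primary torsion. This proves divisibility.

The closures of the groups $A(K)[\ell^\infty]$ are therefore abelian subvarieties over $\mathbb F_Q$. Finitely many of them generate their sum. Let $\bar A$ be the quotient by this sum. By exactness, $\bar A(K)$ is $M'$-primary. For a large prime $m$, the $M'$-part of $\bar A(\mathbb F_{Q^m})$ equals that of $\bar A(\mathbb F_Q)$. So $\#\bar A(\mathbb F_{Q^m})$ stays bounded as $m$ runs through the primes, which forces $\bar A=0$. ∎

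### 3.2. Avoiding a subset of codimension two

**Proposition 3.2.1.** *Let $J_1,J_2$ be abelian varieties of dimension $g\geq2$ over $\mathbb F_Q$, and let $\theta$ be a principal polarization of $J_1$. Let $S\ni p$ be a finite set of primes such that $J_1[\ell](k)\subset J_1(\mathbb F_Q)$ for $\ell\in S$. Let $\alpha$ be a Galois-equivariant isomorphism between the groups of points of $J_1$ and $J_2$ of order prime to $S$.*

*Let $C\subset J_1$ be a geometrically irreducible divisor over $\mathbb F_Q$ of class $c\theta$, with $c\in\mathbb Z_{>0}$. Let $Z\subset J_{2,k}$ be closed of codimension at least two, and let $r$ be a prime. Then there is a point $x\in C(k)$ of order prime to $S$ such that*
$$p^i\alpha x\notin Z\quad\text{for all }i\geq0,\qquad v_r[\mathbb F_Q(x):\mathbb F_Q]\leq v_r(gc^2).$$

*Proof.* **Step 1: removing the $S$-part.** Let $e$ be a product of powers of primes in $S$. The geometric components of $[e]^{-1}C$ form a torsor under a quotient of $J_1[e](k)$. Let $\delta$ be their number.

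Dividing by the infinitesimal kernel and by the stabilizer of a component gives an étale isogeny of degree $\delta$ onto $J_1$. It pulls $C$ back to a sum of $\delta$ translates of a divisor $C'$. Comparing Euler characteristics of the associated line bundles gives $\delta c^g=\delta^g\chi(\mathcal O(C'))$. Hence $\delta\mid c^2$.

Choose $e=e_0$ with $\delta$ maximal. For $\ell\in S$, the Galois group acts on $J_1[\ell^\infty](k)$ through a pro-$\ell$ group. It therefore acts on the $\ell$-primary factor of the torsor through an $\ell$-group. So some component $C_0$ is defined over an extension of degree dividing $c^2$. We replace $\mathbb F_Q$ by this extension.

Let $e_1$ be the exponent of the $S$-part of $J_1(\mathbb F_{Q^g})$, and put $e=e_0e_1$. By maximality of $\delta$, the ample divisor $D=([e_1]^{-1}C_0)_{\rm red}$ is geometrically irreducible. If $m$ is prime to $S$, then $J_1(\mathbb F_{Q^{gm}})$ and $J_1(\mathbb F_{Q^g})$ have the same $S$-part. Thus $e$ maps $D(\mathbb F_{Q^{gm}})$ to points of $C$ of order prime to $S$.

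**Step 2: two restrictions of scalars.** Choose a prime $b>g^2$ outside $S\cup\{r\}$. Let $K$ be the union of the fields $\mathbb F_{Q^m}$ with $m$ prime to $S$ and to $rgb$. Let $K'/K$ be the extension of degree $gb$.

Write $\operatorname{Res}_a$ for Weil restriction from $\mathbb F_{Q^a}$ to $\mathbb F_Q$. For an abelian variety $A$, put $R_aA=(\operatorname{Res}_aA)/A$. Geometrically, this is $A^a$ modulo the diagonal. Put $RA=R_bR_gA$. There is a natural homomorphism
$$\kappa:A(K')\longrightarrow RA(K).$$
The map $\alpha$ induces an equivariant isomorphism between the points of $RJ_1$ and $RJ_2$ of order prime to $S$, compatible with $\kappa$.

We may enlarge $Z$ so that it is defined over $\mathbb F_Q$. Put $N=g(g-1)=\dim R_gJ_2$. The image of $\operatorname{Res}_gZ$ in $R_gJ_2$ has dimension at most $g(g-2)<N$. Hence $\kappa(Z(K'))$ lies in a closed set $Z_2\subset RJ_2$ with
$$\dim Z_2\leq b(N-1)<(b-1)N=\dim RJ_2.$$

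**Step 3: lifting points to $D$.** Any $g$ translates of an ample divisor meet. So $V=\operatorname{Res}_gD\to R_gJ_1$ is surjective, and it is generically finite by dimension.

Let $A'\to R_gJ_1$ be the maximal étale cover through which this map factors generically. By the theorems of Lang and Serre–Lang, $A'$ is an abelian variety over $\mathbb F_Q$, and this cover is an isogeny $\psi$ followed by a rational translation. Shrink $V$ so that $V\to A'$ is, up to a universal homeomorphism, a finite étale cover of an open set.

We claim that the general geometric fibre of $\operatorname{Res}_bV\to R_bA'$ is irreducible. Such a fibre is the fibre product of $b$ general translates of $V\to A'$. The branch divisors of these translates have no common components. The monodromy group of the product therefore contains, in each factor separately, the normal subgroup generated by inertia. This subgroup is transitive on the sheets, by purity of the branch locus and maximality of $A'$. The claim follows.

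The rational translation disappears on applying $R_b$. By Lang–Weil, a geometrically irreducible variety over $K$ has a $K$-point. Hence there is a proper closed set $Z_1\subset RJ_1$ such that every $t\in RJ_1(K)\setminus Z_1$ of order prime to $\deg\psi$ has the form $\kappa(x_1)$ with $x_1\in D(K')$.

**Step 4: the choice of $t$.** By Lemma 3.1.2, choose a finite set $\Sigma$ of primes, outside $S$ and not dividing $rgb\deg\psi$, such that both groups $RJ_j(K)[\Sigma^\infty]$ are dense. The map $t\mapsto\alpha(et)$ is an isomorphism between these divisible groups. By Lemma 3.1.1, there is a $t$ in the first group with $t\notin Z_1$ and $p^i\alpha(et)\notin Z_2$ for all $i$.

Write $t=\kappa(x_1)$ with $x_1\in D(K')$, and put $x=ex_1$. Then $\kappa(p^i\alpha x)\notin Z_2$, so $p^i\alpha x\notin Z$. The bound on the degree follows from the construction of $K'$. ∎

## 4. Theta divisors in cyclic towers

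Fix a prime $n\neq p$. Call a rank-one direct summand $\lambda$ of the Tate module $T_nJ$ *generic* if it is not an eigenline of any element of $\operatorname{End}(J)\otimes\mathbb Q$ outside $\mathbb Q$. The non-generic lines form a meagre set.

Fix a generic line, and put $T=\lambda\otimes\mathbb Q_n/\mathbb Z_n\subset J$. Applying genericity to idempotents shows that $T$ is Zariski dense. By Lemma 3.1.1, $T$ meets every proper closed subset of $J$ in a finite set.

Put $T_m=T[n^m]$. Let $f:X_m\to X$ be the cyclic cover with $f_*\mathcal O=\bigoplus_{a\in T_m}a$, and let $J_m$ be its Jacobian. For $y\in J_m$, the pull-back of $\Theta(f^*W)$ along $x\mapsto f^*x+y$ is $\Theta(W\otimes f_*y)$. At $y=0$ it is $\sum_{a\in T_m}(\Theta(W)-a)$.

### 4.1. The classes of the components

**Proposition 4.1.1.** *Suppose $\chi(W)=0$ and $\Theta(W)\neq J$. For all large $m$ and general $y\in J_m$, the locus $\Theta(W\otimes f_*y)$ is a divisor, and the class of each of its components is a positive integer multiple of $\theta$.*

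*Proof.* Let $D$ be a component of $\Theta(f^*W)$, and let $\bar D$ be the sum of its distinct conjugates under $G=\operatorname{Gal}(X_m/X)$. Via the principal polarization, the class of $\bar D$ is an endomorphism of $J_m$ commuting with $G$. It preserves $f^*J=J/T_m$, which is the identity component of the fixed locus. Let $u\in\operatorname{End}(J)\otimes\mathbb Q$ be the induced element. The pull-back of $\bar D$ to $J$ has class $n^mu$.

This pull-back is a $T_m$-invariant subdivisor of $\sum_a(\Theta(W)-a)$. The multiplicities in this sum, and the stabilizers in $T_m$ of its components, are bounded independently of $m$. Hence $u$ lies in a finite set independent of $m$.

On the other hand, $u$ preserves the lattice $T_nJ+n^{-m}\lambda$. A fixed element which does so for infinitely many $m$ has $\lambda$ as an eigenline. So for large $m$ we have $u\in\mathbb Q$. All conjugates of $D$ have the same pull-back to $J$, whose class is therefore a rational multiple of $\theta$.

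The inverse image of $D$ under $J\times J_m\to J_m$, $(x,y)\mapsto f^*x+y$, is a prime divisor. The components of its geometric generic fibre over $J_m$ are Galois conjugate, hence numerically equivalent. Each therefore has class a rational multiple of $\theta$. The multiple is an integer because $\theta$ is principal. Spreading out gives the assertion. ∎

### 4.2. Separation

Let $\mathcal W$ be a bundle with $\chi(\mathcal W)=0$. We choose local parameters at the points under consideration. For $L\notin\Theta(\mathcal W)$, $x\in X$ and $v$ in the fibre of $\mathcal W\otimes L$ at $x$, let $\mathsf S_L(\cdot,x)v$ be the unique section of $\mathcal W\otimes L(x)$ with residue $v$.

A *loop* of length $l+1$ consists of:

- distinct points $x_0,\dots,x_l\in X$;
- elements $\chi_0,\dots,\chi_l\in J$ with sum zero, such that no proper non-empty subsum lies in $\Theta(\mathcal W)$;
- a vector in the fibre of $\chi_i$ at $x_i$, for each $i$.

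For $s\in H^0(\mathcal W)$ and $t\in H^0(\Omega_X\otimes\mathcal W^\vee)$, consider
$$t(x_l)\,\mathsf S_{\chi_0+\dots+\chi_{l-1}}(x_l,x_{l-1})\cdots\mathsf S_{\chi_0}(x_1,x_0)\,s(x_0),\tag{4.1}$$
where at each $x_i$ we multiply by the chosen vector. Summing (4.1) over all orderings of $\{0,\dots,l\}$ defines, by Serre duality, a linear map $H^0(\mathcal W)\to H^1(\mathcal W)$. We call it the *map of the loop*.

**Lemma 4.2.1.** *Let $V_j$ be finitely many pairwise non-isomorphic stable bundles with $\chi(V_j)=0$. Suppose that $\Theta=\bigcup_j\Theta(V_j)$ is a divisor with ample components, and that it has no component in common with $-\Theta$. Then the maps of the loops for $\bigoplus V_j$ span $\bigoplus_j\operatorname{Hom}(H^0(V_j),H^1(V_j))$.*

This is proved in the Appendix.

**Proposition 4.2.2.** *Let $W_0,W_1$ be stable bundles with $\chi(W_\epsilon)=0$, such that both $\Theta(W_\epsilon)$ are divisors with ample components. Suppose that $W_0\otimes a\not\cong W_1$ for all $a\in T$. Then, for all large $m$ and general $y\in J_m$, the set*
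$$\Theta(W_0\otimes f_*y)\cap\Theta(W_1\otimes f_*y)$$
*has codimension at least two in $J$.*

*Proof.* **Step 1: reduction to a local statement.** If the conclusion fails for $m$, then $\Theta(f^*W_0)$ and $\Theta(f^*W_1)$ have a common component dominating $J_m/f^*J$. Its pull-back to $J$ is a non-zero $T_m$-invariant divisor. It therefore contains a component $C$ of $\Theta(W_0)$.

So it suffices to find, on each such $C$, a point $L$ with the following property: for all large $m$, the two divisors $\Theta(f^*W_\epsilon)$ have no common component through $f^*L$.

Consider the $v\in J$ with $C'=-C''+v$ for some components $C',C''$ of $\Theta(W_0)\cup\Theta(W_1)$. By ampleness they form a finite set $\mathcal F$. Since $C$ meets each coset of $T$ in a finite set, we can choose $L\in C$ with $2L\notin\mathcal F+T$.

Let $\mathcal H\subset T$ be the finite set of $a$ such that $W_0\otimes L\otimes a$ or $W_1\otimes L\otimes a$ has a section. Let $V_j$ represent the isomorphism classes of the bundles $W_\epsilon\otimes L\otimes a$ having a section. Each class belongs to exactly one $\epsilon$. By the choice of $L$, Lemma 4.2.1 applies to the $V_j$.

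**Step 2: the choice of loops.** Choose loops whose maps form a basis of the space in Lemma 4.2.1. This is an open condition. We may thus assume that all their points $x_i$ are distinct, and that their $\chi_i$ lie in $T$ and avoid any given proper closed condition.

Let $w$ be a common multiple of the lengths of the loops. Give an index $i$ in a loop of length $l+1$ the weight $w_i=w/(l+1)$. We impose the following condition on integers $m_i\geq0$:

> If $0<\sum m_iw_i\leq w$ and $\sum m_i\chi_i\in\mathcal H-\mathcal H$, then $(m_i)$ is the characteristic function of one loop.

This holds for general $\chi_i$. Indeed, $\sum m_i\chi_i$ is a non-constant function of the $\chi_i$ unless $(m_i)$ is constant on each loop.

Choose also a formal arc through $0\in J$, with parameter $z$, not contained in any $\Theta(V_j)$. Represent it by a gluing function at a further point $x_*$.

**Step 3: a two-parameter deformation.** Take $m$ so large that $T_m$ contains $\mathcal H$ and all $\chi_i$. Let $u_i$ be the local parameter at $x_i$. Let $\xi_i$ be a local section of the summand $\chi_i$ of $f_*\mathcal O$, whose value at $x_i$ is the chosen vector. The gluing functions $1+\tau^{w_i}\xi_i/u_i$ over the $x_i$, together with the one over $x_*$, define a deformation of $f^*L$ over $k[[z,\tau]]$.

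We compute the cohomology of $\bigoplus_{a\in T_m}W_\epsilon\otimes L\otimes a$ by the map $d$ which sends a section on $X\setminus\{x_*,x_i\}$ to its principal parts. The deformation replaces $d$ by $d+\partial$, where
$$\partial=z\,e_*+\sum_i\tau^{w_i}e_i .$$
Here $e_i$ takes the principal part at $x_i$ after multiplying by $\xi_i/u_i$. It shifts the $T_m$-grading by $\chi_i$, whereas $e_*$ preserves the grading.

Choose graded splittings, making the same choices for isomorphic summands. Let $\iota$ be the inclusion of $H^0$, let $\operatorname{pr}$ be the projection to $H^1$, and let $h$ be the partial inverse of $d$. After eliminating the acyclic part, the pull-back of $\Theta(f^*W_\epsilon)$ is defined by the determinant of
$$M_\epsilon(z,\tau)=\sum_{j\geq0}(-1)^j\operatorname{pr}\circ\,\partial(h\partial)^j\circ\iota:\ H^0[[z,\tau]]\longrightarrow H^1[[z,\tau]].$$

The matrix $M_\epsilon(z,0)$ is block diagonal with non-zero determinant. After changing bases over $k[[z]]$ in each block, it equals $\operatorname{diag}(z^{\nu_j})$ with $\nu_j\geq1$.

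The spaces $H^0$ and $H^1$ have degrees in $\mathcal H$. By Step 2, the coefficients of $\tau,\dots,\tau^{w-1}$ therefore vanish. The coefficient of $\tau^w$ at $z=0$ is the sum, with signs, of the maps of the loops. By rescaling one vector in each loop, we can prescribe this sum freely on every $V_j$. We may thus arrange that
$$M_\epsilon=\operatorname{diag}(z^{\nu_j})+\tau^w\bigl(c_\epsilon I+O(z,\tau)\bigr),$$
with distinct $c_0,c_1\in k^\times$.

**Step 4: comparison of roots.** A common component through $f^*L$ would give a common non-unit factor of $\det M_0$ and $\det M_1$. By Weierstrass preparation, they would have a common root $z$ of positive valuation in an algebraic closure of $k((\tau))$.

Normalize $v(\tau)=1$. The error terms in $M_\epsilon$ have valuation greater than $w$. So $M_\epsilon$ can be singular only if $v(z^\nu+c_\epsilon\tau^w)>w$ for some exponent $\nu$. This forces $\nu=w/v(z)$, which is the same for both $\epsilon$. Hence $c_0=c_1$, a contradiction. ∎

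## 5. Reconstruction of the curve

Let $\alpha:\Delta_4(X_1)\to\Delta_4(X_2)$ be an isomorphism. Call $\alpha$ *almost equivariant* if, for suitable models over some $\mathbb F_q$, it commutes with Frobenius on $H_\ell$ for all $\ell$ outside a finite set $S$.

In §§5.1–5.2 we assume that $\alpha$ is almost equivariant. We take $p\in S$, and enlarge $q$ so that $J_1[\ell](k)$ is rational for all $\ell\in S$. Then $\alpha$ is Galois-equivariant on characters of order prime to $S$.

### 5.1. Representations fixed by Frobenius

For each prime $r$, choose a power $c(r)$ of $r$ such that the $r$-part of $\#\mathrm{GL}_{2g}(\mathbb F_n)$ divides $c(r)$ for infinitely many primes $n$. This is possible by Dirichlet's theorem: take $n\equiv1+r^2\pmod{r^3}$. For $r>2g+1$ we can take $c(r)=1$, using primitive roots modulo $r$. Fix $r$, and put
$$\sigma=\varphi_r^{c(r)},\qquad d=g(p-1)^2.$$

**Proposition 5.1.1.** *Let $\rho$ be an irreducible ordinary representation of $\Delta_3(X_1)$, of dimension prime to $r$ and fixed by $\sigma$. Then $\alpha\rho$ is fixed by $\sigma^d$.*

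*Proof.* Put $\rho_0=\alpha\rho$ and $\rho_1=\sigma^d\rho_0$, and suppose that $\rho_0\not\cong\rho_1$.

Choose a prime $n$ as above which divides neither $pr$ nor the order of the image of $\rho$. Then $\sigma$ acts trivially on both $T_nJ_j$, hence on $\mu_{n^\infty}$. By coprimality, it acts trivially on the maximal pro-$n$ quotients of both fundamental groups. Irreducible representations of $n$-groups are monomial, so $\sigma$ fixes every representation of these quotients. Choose generic lines in $T_nJ_1$ and $T_nJ_2$ that correspond under $\alpha$.

We twist twice. First, by Proposition 4.1.1 and Lemma 3.1.1, we find $m$ and $y\in J_{2,m}[n^\infty]$ such that:

- $\eta=\operatorname{Ind}y$ is irreducible;
- $\rho_0\otimes\eta$ is ordinary;
- all components of all $\Theta((\rho_0\otimes\eta)^{[i]})$ are ample.

Indeed, there are only finitely many $\rho_0^{[i]}$, so it is enough that all $p^iy$ avoid one proper closed set.

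Replace $\rho$ by $\rho\otimes\alpha^{-1}\eta$. This representation still satisfies the hypotheses; it is irreducible because the two factors have images of coprime orders. The new $\rho_0$ and $\rho_1$ have non-isomorphic restrictions to the kernel of the maximal pro-$n$ quotient. So they are not twists of each other by a character of $n$-power order. By Lemma 2.2.2, Proposition 4.2.2 applies to each pair $B\otimes E_{\rho_0^{[i]}}$, $B\otimes E_{\rho_1^{[i]}}$.

Second, apply Proposition 4.1.1 on $X_1$ and Proposition 4.2.2 on $X_2$. For large $m$, the map $\alpha$ identifies the divisible groups $J_{1,m}[n^\infty]$ and $J_{2,m}[n^\infty]$. By Lemma 3.1.1, we find $y\in J_{1,m}[n^\infty]$ such that $\tilde\rho=\rho\otimes\operatorname{Ind}y$ has these two properties:

1. $\Theta(\tilde\rho)$ is a divisor whose components have classes in $\mathbb Z_{>0}\,\theta$.
2. The finite union
$$Z=\bigcup_i\Bigl(\Theta\bigl((\alpha\tilde\rho)^{[i]}\bigr)\cap\sigma^d\,\Theta\bigl((\alpha\tilde\rho)^{[i]}\bigr)\Bigr)$$
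has codimension at least two in $J_2$.

The divisor $\Theta(\tilde\rho)$ is $\sigma$-stable, of class $(p-1)\dim\tilde\rho\cdot\theta$, and $r\nmid\dim\tilde\rho$. Group its components into $\sigma$-orbits. Some component $C$, of class $c\theta$ and with orbit of size $o$, must satisfy $v_r(oc)\leq v_r(p-1)$.

Apply Proposition 3.2.1 over the field of definition of $C$. We obtain a character $x\in C$ of order prime to $S$, with $p^i\alpha x\notin Z$ for all $i$. Since $v_r(ogc^2)\leq v_r(d)$, the point $x$ is fixed by $\sigma^d$. Hence so is $\alpha x$.

As $x\in\Theta(\tilde\rho)$, the representation $\tilde\rho\otimes x$ of $\Delta_3(X_1)$ is not ordinary. By Lemma 2.2.1, neither is $\alpha\tilde\rho\otimes\alpha x$. Thus $p^i\alpha x\in\Theta((\alpha\tilde\rho)^{[i]})$ for some $i$. Applying $\sigma^d$ gives $p^i\alpha x\in Z$, a contradiction. ∎

### 5.2. Almost equivariant isomorphisms are geometric

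Write $\Pi$ for the fundamental group of $X_1$. Let $\delta=\alpha^{-1}\sigma^d\alpha\in\operatorname{Aut}\Delta_4(X_1)$. We let $\delta$ act on representations by also applying $\sigma^d$ to the coefficients.

**Proposition 5.2.1.** *There is a lift of $\sigma^d$ to $\Pi\rtimes\mathfrak G$ which acts as $\delta$ on $H$. It also acts as $\delta$ on $N^{\rm ab}\otimes\mathbb Z_\ell$, for every $\ell\neq p,r$ and every $N$ which is the inverse image of an open characteristic subgroup of $H$.*

*Proof.* Let $P$ be a Sylow $r$-subgroup of $\Pi\rtimes\overline{\langle\sigma\rangle}$. Then $P_0=P\cap\Pi$ is a Sylow $r$-subgroup of $\Pi$. Let $K$ be the fixed field of $\sigma$.

For the moment, let $N$ be the inverse image of any open characteristic subgroup of $\Delta_2(X_1)$, and put $G=\Pi/N$. Let $\mathcal M(N)$ be the group of characters of $N$ of order prime to $pr$. The cover $Y$ corresponding to $NP_0$ has degree prime to $r$, and $NP$ gives it a model over $K$. The divisible group $\mathcal M(N)^P$ consists of the points of $J_Y(K)$ of order prime to $pr$.

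**Step 1.** For $y\in\mathcal M(N)^P$, the representation $\operatorname{Ind}_{NP_0}^\Pi y$ factors through $\Delta_3$ and is fixed by $\sigma$. It is ordinary if all $p^iy$ avoid the divisor $\Theta(B_Y)$. It is irreducible if the stabilizer of $y$ in $G$ is the image $\bar P_0$ of $P_0$. By Lemma 2.1.1(1), this holds outside a proper closed subset of $J_Y$.

When both conditions hold, Proposition 5.1.1 shows that $\delta$ fixes the induced representation. Restricting to $N$ gives $\delta y=\gamma y$ for some $\gamma\in G$.

Take $\Sigma$ as in Lemma 3.1.2, avoiding $p$ and $r$. By Lemma 3.1.1, the divisible group $J_Y(K)[\Sigma^\infty]$ is the union of the subgroups $\{y:\delta y=\gamma y\}$ and finitely many proper subgroups. So one $\gamma$ works on the whole group. Enlarging $\Sigma$, one $\gamma$ works on all of $\mathcal M(N)^P$.

If $N'\subset N$, the restriction $\mathcal M(N)^P\to\mathcal M(N')^P$ has finite kernel and divisible source. Hence an element of $\Pi$ which works for $N'$ also works for $N$. By compactness, we may change $\delta$ by an inner automorphism so that it fixes $\mathcal M(N)^P$ pointwise for every $N$.

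**Step 2.** For $x\in\Pi$, let $[x]\in\mathbb Z[G]$ be the sum of the elements in the image of
$$D(x)=\{axa^{-1}u:\ a\in P,\ u\in P_0\}.$$
This set is stable under conjugation by $P$, so $[x]$ preserves $\mathcal M(N)^P$. Therefore $\delta([x])-[x]$ annihilates $\mathcal M(N)^P$.

That group is Zariski dense in the pull-back of $J_Y$, which is the image of $\sum_{u\in\bar P_0}u$. By Lemma 2.1.1(1),
$$\delta([x])\sum_{u\in\bar P_0}u=\#\bar P_0\cdot[x]\qquad\text{in }\mathbb Z[G].$$
The element $\delta(x)$ occurs on the left with positive coefficient. So it lies in the image of $D(x)$ in $G$. Passing to the limit over $N$, it lies in the image of $D(x)$ in $\Delta_2$.

**Step 3.** Now let $N$ be as in the statement, and let $x\in N$. In $\Delta_2$ we have $\delta(x)=axa^{-1}u$, with $a\in P$ and $u\in P_0\cap N$. Let $\Lambda$ be a product of finitely many of the groups $N^{\rm ab}\otimes\mathbb Z_\ell$ with $\ell\neq p,r$. The image of $u$ in $\Lambda$ is zero, so $\delta x\in Px$ for every $x\in\Lambda$.

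The group $P$ acts on $\Lambda$ through a finite quotient. Thus $\Lambda$ is a finite union of subgroups $\ker(\delta-a)$. One of them has finite index, and so equals the torsion-free group $\Lambda$.

Shrinking $N$ replaces $\Lambda$ by a group mapping to it with finite cokernel. By compactness, a single $a\in P$ therefore works for all $N$ and $\ell$. By Lemma 2.1.1(1), $a$ and $\delta$ also agree on every $\Pi/N$, hence on $H$.

Finally, $\delta$ acts as $\sigma^d$ on almost all $H_\ell$. By Lemma 2.1.1(2), $a$ lifts $\sigma^d$. ∎

The next argument, which passes from point counts to Zilber's theorem, follows Booher and Voloch [BV20]; see also [Yam26, §2]. We use Zilber's theorem [Zil14, Theorem 1.3] in the following form, as in [BV20]. *If a group isomorphism $J_1(k)\to J_2(k)$ carries an Abel–Jacobi image of $X_1(k)$ onto an Abel–Jacobi image of $X_2(k)$, then it is induced by an isomorphism of schemes $X_1\to X_2$.*

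**Proposition 5.2.2.** *An almost equivariant $\alpha$ agrees on $H$ with an isomorphism of schemes $X_1\to X_2$.*

*Proof.* The integer $c(r)d$ is prime to $r$ for almost all $r$. So the elements $\varphi_r^{c(r)d}$ topologically generate an open subgroup of $\mathfrak G$. Enlarge $q$ so that this subgroup is $\mathfrak G$.

By Proposition 5.2.1, $\alpha$ is then Galois-equivariant on $H$. It gives an equivariant isomorphism $\psi:J_1(k)\to J_2(k)$. Embed $X_j$ in $J_j$ using the rational point.

For $Q=q^m$, let $Y_j\to X_j$ be the pull-back of the Lang isogeny $\varphi^m-1$. These covers correspond under $\alpha$, and their groups $G_j=J_j(\mathbb F_Q)$ are identified by $\psi$. Choose $\ell\nmid p\,\#G_j$. For $\gamma\in G_j$, the Lefschetz formula gives
$$\operatorname{tr}\bigl(\gamma^{-1}\varphi^m\mid H_1(Y_j,\mathbb Z_\ell)\bigr)=1+Q-\#G_j\cdot\mathbf 1_{X_j(\mathbb F_Q)}(\gamma).$$

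Modulo $\ell$, this trace is unchanged if $\varphi^m$ is replaced by its component prime to $\ell$. Indeed, its $\ell$-component acts unipotently and commutes with the other operators. By Proposition 5.2.1, the components prime to $\ell$ correspond under $\alpha$ up to a deck transformation. Therefore
$$\psi(X_1(\mathbb F_Q))=X_2(\mathbb F_Q)+h_m\qquad\text{for some }h_m\in J_2(\mathbb F_Q).$$

Two distinct translates of $X_2$ meet in at most two points. So $h_m=h_{m'}$ whenever $m\mid m'$ and $\#X_2(\mathbb F_{q^m})>2$. Hence $\psi(X_1(k))$ is a translate of $X_2(k)$ containing $0$, that is, an Abel–Jacobi image. Zilber's theorem shows that $\psi$ comes from an isomorphism of schemes. Since $H$ is the Tate module of $J(k)$, the assertion follows. ∎

### 5.3. The main theorem

**Theorem 5.3.1.** *Every isomorphism $\alpha:\Delta_4(X_1)\to\Delta_4(X_2)$ agrees on $H$ with a unique isomorphism of schemes $X_1\to X_2$.*

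*Proof.* Uniqueness is Lemma 2.1.1(2). By Proposition 5.2.2, it remains to show that $\alpha$ is almost equivariant.

Let $\Gamma$ be the image of $\operatorname{Aut}\Delta_4(X_1)$ in $\operatorname{Aut}(H)$. It is profinite, because $\Pi$ is finitely generated. An automorphism of $\Delta_4(X_1)$ which is trivial on almost all $H_\ell$ is almost equivariant. By Proposition 5.2.2 and Lemma 2.1.1(2), it is trivial on $H$. In other words:

> $(*)$ An element of $\Gamma$ acting trivially on almost all $H_\ell$ is trivial.

By Jordan's theorem, there is an integer $e\geq1$ such that $e$-th powers commute in every finite subgroup of $\mathrm{GL}_{2g}$ in characteristic zero. We claim that $e$-th powers commute in $\Gamma$.

Let $\bar\Gamma$ be a finite quotient of $\Gamma$, and let $\Gamma'\subset\Gamma$ be a minimal closed subgroup mapping onto it. The kernel of $\Gamma'\to\bar\Gamma$ lies in the Frattini subgroup. So the order of $\Gamma'$ involves only primes dividing $\#\bar\Gamma$. For every $\ell\nmid p\,\#\bar\Gamma$, the image of $\Gamma'$ in $\mathrm{GL}(H_\ell)$ is therefore finite.

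Thus $[a^e,b^e]$ acts trivially on almost all $H_\ell$, for all $a,b\in\Gamma'$. By $(*)$, it is trivial. The same identity then holds in $\bar\Gamma$. As $\bar\Gamma$ was arbitrary, the claim follows.

Choose models of both curves over $\mathbb F_q$. Let $\phi_1$ be the Frobenius of $X_1$, and let $\phi_2$ be the Frobenius of $X_2$, transported by $\alpha^{-1}$. By the claim, $\phi_2^e$ commutes with $\phi_1^e$ on $H$. So $\phi_2^e$ is an almost equivariant automorphism of $\Delta_4(X_1)$. By Proposition 5.2.2, it acts on $H$ as an element of $\operatorname{Aut}(X_1)$.

Since $\mathfrak G$ has finite index in $\operatorname{Aut}(X_1)$, some power $\phi_2^a$ with $a\geq1$ acts on $H$ as an element of $\mathfrak G$. Both $\phi_1$ and $\phi_2$ act on $\det H_\ell$ by $q^g$ for $\ell\neq p$. By Lemma 2.1.1(2), this element of $\mathfrak G$ is $\phi_1^a$. Hence $\alpha$ is almost equivariant over $\mathbb F_{q^a}$. ∎

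### 5.4. Consequences

**Corollary 5.4.1.** *Statement (1) of Theorem 2 holds.*

*Proof.* Let $Y_1\to X_1$ be a Galois cover whose group is a quotient of $\Delta_m$. Let $Y_2\to X_2$ be the corresponding cover. The given isomorphism $\alpha$ induces $\Delta_4(Y_1)\cong\Delta_4(Y_2)$. Theorem 5.3.1 gives a unique isomorphism $f_Y:Y_1\to Y_2$ inducing the same map on abelianizations.

By uniqueness, $f_Y$ intertwines the deck groups through $\alpha$. It therefore descends to any smaller Galois cover. The descended map agrees with $\alpha$ on a finite-index subgroup of the torsion-free abelianization, so it is the map attached to that cover.

The $f_Y$ thus form an isomorphism of towers inducing $\alpha$ on $\Delta_m$. The same proof applies to the towers of all solvable covers and of all covers. ∎

**Corollary 5.4.2.** *Statement (2) of Theorem 2 holds.*

*Proof.* Spread $X'$ out to a smooth projective family over a smooth connected $k$-variety $U$. Let $\Pi'$ be the prosolvable fundamental group of its geometric generic fibre.

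By Corollary 5.4.1, $\operatorname{Out}(\Pi')\cong\operatorname{Aut}(X)$. The absolute Galois group of $k(U)$ acts trivially on $\det H_\ell$ for all $\ell\neq p$. By Lemma 2.1.1(2), its image in $\operatorname{Out}(\Pi')$ is finite. Replacing $U$ by an open subset of a finite cover, we may assume that this image is trivial.

Given $s\in U(k)$, choose a dominant morphism $\operatorname{Spec}k[[t]]\to U$ centred at $s$. The group $\Pi'$ is centre-free, by Lemma 2.1.1(1). Hence each solvable Galois cover $Y$ of the geometric generic fibre descends to $k((t))$ with its group action. The outer Galois action on its pro-$\ell$ fundamental group is trivial. By the criterion of Oda and Tamagawa [Tam97, Theorem 5.3], this implies that $Y$ has good reduction.

The deck group acts faithfully on the special fibre of the smooth model, and the quotient is the smooth model of the base curve. By purity, the quotient map is étale. So specialization at $s$ is an isomorphism on prosolvable fundamental groups.

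By Theorem 5.3.1, every closed fibre is a Frobenius twist of $X$. The moduli map $U\to M_g$ therefore has finite image, and so it is constant. ∎

## Appendix. Proof of Lemma 4.2.1

Put $\mathcal W=\bigoplus_jV_j\otimes H^0(V_j)^\vee$, and let $s\in H^0(\mathcal W)$ be the tautological section. A non-zero linear form on $\bigoplus_j\operatorname{Hom}(H^0(V_j),H^1(V_j))$ gives a non-zero $t\in H^0(\Omega_X\otimes\mathcal W^\vee)$. Its value on the map of a loop is the sum of (4.1) over all orderings. We must find a loop for which this sum is non-zero.

### A.1. One ordering

Fix $L\notin\Theta$. We claim that
$$t(x_l)\,\mathsf S_L(x_l,x_{l-1})\cdots\mathsf S_L(x_1,x_0)\,s(x_0)\neq0\tag{A.1}$$
for some $l\geq0$ and some distinct points $x_0,\dots,x_l$.

Consider the rational linear forms on $\mathcal W$ given by
$$x\longmapsto t(x_l)\,\mathsf S_L(x_l,x_{l-1})\cdots\mathsf S_L(x_1,x),$$
including $t$ itself. Let $\mathcal V\subset\mathcal W$ be the subbundle they annihilate. Finitely many of the forms suffice to define it, and $\mathcal V\neq\mathcal W$ since $t\neq0$. If the claim fails, then $s$ is a section of $\mathcal V$.

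By construction, for general $x$ and $v$ in the fibre of $\mathcal V\otimes L$ at $x$, the section $\mathsf S_L(\cdot,x)v$ lies in $\mathcal V\otimes L(x)$. Thus, for a general effective divisor $D$,
$$h^0(\mathcal V\otimes L(D))\geq\deg D\cdot\operatorname{rk}\mathcal V.$$
Taking $\deg D$ large gives $\chi(\mathcal V)\geq0$.

The bundle $\mathcal W$ is polystable with $\chi(\mathcal W)=0$. Hence $\mathcal V=\bigoplus V_j\otimes U_j$ for subspaces $U_j\subset H^0(V_j)^\vee$. Since $\mathcal V$ contains the tautological section, it equals $\mathcal W$. This contradiction proves the claim.

### A.2. The orderings do not cancel

Fix points satisfying (A.1). If $l=0$ we are done, so assume $l\geq1$. Use the coordinates $L_j=\chi_0+\dots+\chi_{j-1}$, for $1\leq j\leq l$, on the variety of tuples $(\chi_i)$ with sum zero.

Let $\mathcal P_x$ be the restriction of the Poincaré bundle to $\{x\}\times J$, and put $\mathcal L_j=\mathcal P_{x_j}\otimes\mathcal P_{x_{j-1}}^{-1}$. The term $F_\varpi$ attached to an ordering $\varpi$ is a rational section of $\mathcal L_1\boxtimes\dots\boxtimes\mathcal L_l$ on $J^l$. By (A.1),
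$$0\neq F_{\rm id}\in\bigotimes_{j=1}^lH^0(J\setminus\Theta,\mathcal L_j).$$

Each $\mathcal L_j$ is a non-trivial element of $\operatorname{Pic}^0(J)$, so it has no global sections. Taking polar parts along the components of $\Theta$ is therefore injective on each tensor factor. So there are components $C_1,\dots,C_l$ of $\Theta$ such that $F_{\rm id}$ has non-zero image in the tensor product of the spaces of polar parts along the $C_j$.

Let $\mathcal O$ be the local ring of $J^l$ at the generic point of $\prod C_j$. Let $\vartheta_j$ be a local equation of $C_j$ in the $j$-th factor. The $\vartheta_j$ form a regular system of parameters, and $\bigotimes_jk(C_j)$ embeds in the residue field. After trivializing the line bundle, we conclude that
$$F_{\rm id}\notin\sum_{j=1}^l\mathcal O\Bigl[1\Big/\prod_{i\neq j}\vartheta_i\Bigr].\tag{A.2}$$

The poles of $F_\varpi$ lie on the divisors $\{\chi_I\in\Theta\}$, where $I$ is a proper non-empty initial segment of $\varpi$ and $\chi_I=\sum_{i\in I}\chi_i$. Each $\chi_I$ is a signed sum of distinct coordinates $L_j$. There are three cases.

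- If two or more coordinates occur, the divisor does not contain $\prod C_j$, because $C_i\pm C_j=J$ by ampleness.
- If $\chi_I=-L_j$, it does not contain $\prod C_j$, because $-C_j\not\subset\Theta$.
- Otherwise $\chi_I=L_j$, which means $I=\{0,\dots,j-1\}$.

For $\varpi\neq{\rm id}$, some set $\{0,\dots,j-1\}$ is not an initial segment of $\varpi$. So $F_\varpi$ lies in the right-hand side of (A.2). Hence $\sum_\varpi F_\varpi\neq0$, and a general choice of the $\chi_i$ gives the required loop. ∎
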